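\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\E}{\mathbf{E}}

\begin{document}

\title{Approximating Transshipment in Undirected Graphs\\ in Time $O(m\log^{0.51} n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\textit{We give a randomized algorithm that takes an undirected graph with $n$
vertices, $m$ edges and polynomially bounded integer lengths, together with a
vector of supplies and demands, and routes these at cost at most $1+\epsilon$
times the minimum. For $\epsilon\ge 1/\log n$, its running time is
\[
O\left(m\,\epsilon^{-1}\sqrt{\log n}\,(\log\log n)^{3/2}
 + m\,\epsilon^{-2}(\log\log n)^{3}\right).
\]
The best previous bounds were $m\log^{O(1)}n$, with several logarithmic factors.
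If $m\ge n^{1+\gamma}$ for a constant $\gamma>0$, the time can be reduced to
$O(m/\epsilon)$. Our main tool is a data structure that uses random walks to
find the edges on which a dual solution is badly infeasible, while examining few
of the others.}
\end{abstract}

\section{Introduction}

In the transshipment problem, one must move a commodity from the vertices that
supply it to the vertices that demand it, paying for each unit the distance that
it travels. The problem is also known as uncapacitated minimum-cost flow, and
its value is the earth mover's distance in the metric of the graph. With a
single supplier, it is the single-source shortest path problem.

Shortest paths take time $O(m\log n)$ with a binary heap, and less with integer
priority queues. Algorithms for general demands have been much slower, even when
they only approximate the cost. Sherman~\cite{She17} obtained a
$(1+\epsilon)$-approximation in time $m^{1+o(1)}\epsilon^{-2}$. Li~\cite{Li20}
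and Andoni, Stein and Zhong~\cite{ASZ20} improved this to
$m\epsilon^{-2}\log^{O(1)}n$. Rozho\v{n} \textit{et al.}~\cite{RGHZL22} and
Fox~\cite{Fox24} gave deterministic algorithms with a bound of the same form.
Exact solutions can be found in time $m^{1+o(1)}$ by the algorithm of Chen
\textit{et al.}~\cite{CKLPPS22}, and in time $m\log^{O(1)}n$ by a recent
algorithm of Wice~\cite{Wic26}.

The approximation algorithms share a plan. They build a crude solver, with
approximation ratio $\alpha$, and boost its accuracy by an iterative method. The
standard analysis allows $O(\alpha^{2}\epsilon^{-2}\log n)$ iterations, each of
which reads the whole graph~\cite{BFKL21,Zuz23}. The crude solver is typically
an oblivious routing or a spanner of linear size, and on expanders of large
girth both have $\alpha=\Omega(\log n)$. So, even a boosting method that needed
only $\alpha$ iterations would take time $\Omega(m\log n)$.

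We show that transshipment can be approximated in time $o(m\log n)$ on every
undirected graph (Theorem~\ref{thm:main}). To our knowledge, even
$O(m\log n)$ was open, for any constant approximation ratio. We obtain linear
time when the graph is polynomially dense (Theorem~\ref{thm:dense}). We do not
obtain linear time for sparse graphs.

Our algorithm repeatedly solves the problem on a forest with a few extra edges.
It examines the dual solution, and makes an edge of the graph one of the extra
edges if its dual constraint is violated badly or often. An edge can therefore
be violated badly only once, and the number of passes over the graph is governed
by the size of that one violation. A spanner bounds this size by $O(\log n)$. We
show that violations larger than about $\sqrt{\log n}$ can be found, and removed,
without making a pass. The reason is that random walks of length $O(\log n)$ from
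the two ends of a typical edge have similar distributions, whereas a Lipschitz
function typically changes by only $O(\sqrt{\log n})$ along such a walk.

Several of our ingredients come from earlier work. Trees with a few extra edges
were used to solve linear systems by Vaidya and by Spielman and
Teng~\cite{ST03}, and for transshipment by Li~\cite{Li20}. Our forest is a
truncation of the tree of Fakcharoenphol, Rao and Talwar~\cite{FRT04}, which we
compute from Cohen's least-element lists~\cite{Coh97} as in~\cite{BGS17}.
Solving on a sample and then adding the violated constraints is the method of
Clarkson~\cite{Cla95}. Assadi, Hoppenworth and Sundaresan~\cite{AHS26} combined
sampling, spanners and multiplicative weights to find shortest paths in streams.
The closest relative of our data structure is that of van den Brand
\textit{et al.}~\cite{BLN20}, which finds edges with large potential differences
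by means of an expander decomposition. It loses polylogarithmic factors in both
its threshold and its construction time, and we can afford neither loss.

\subsection{Background and Notation}

Throughout, $G=(V,E)$ is a connected simple graph with $n$ vertices, $m$ edges
and positive integer lengths $\ell_e\le n^{O(1)}$. We write $d(u,v)$ for distance
in $G$. Each edge gives two opposite \textit{arcs}, which inherit its length and
any other quantity that we attach to it.

A \textit{demand} is a vector $b\in\mathbb{R}^V$ whose entries sum to zero. A
\textit{flow} $f$ assigns a non-negative number to each arc. It \textit{routes}
$b$ if the net flow out of every vertex $v$ is $b_v$, in which case we write
$Bf=b$. Its cost is $\cost(f)=\sum_a\ell_af_a$. The input includes a demand
$b\neq0$, and $\opt$ denotes the least cost of routing it.

A \textit{potential} is a real function $\phi$ on the vertices. For an arc
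$a=(u,v)$ we set $\nabla_a\phi=\phi(u)-\phi(v)$, so that
\begin{equation}\label{eq:dual}
 \phi\cdot Bf=\sum_a f_a\nabla_a\phi .
\end{equation}
The \textit{steepness} of an edge is $|\nabla_e\phi|$ divided by its length. We
call $\phi$ \textit{feasible} on a set of edges if each of them has steepness at
most $1$. These definitions also apply to the auxiliary graphs that we build.

We work on a word RAM, and charge unit time for an arithmetic operation on real
numbers and for drawing a number from a fixed distribution. We assume that $n$
is large and that $1/\log n\le\epsilon\le1$. For smaller $\epsilon$, the known
bounds already have the form $m\epsilon^{-O(1)}$. Our proofs give the ratio
$1+O(\epsilon)$, and they are unaffected if $\epsilon$ is first divided by a
constant. ``With high probability'' means with probability $1-n^{-c}$ for any
desired constant $c$.

\subsection{Solving Small Instances}

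We apply the following theorem to graphs that are smaller than $G$ by a large
power of $\log n$.

\begin{theorem}[Near-Linear Solver \cite{Li20,RGHZL22}]\label{thm:solve}
Given a connected graph with $\mu\le n^{O(1)}$ edges and positive integer lengths
at most $n^{O(1)}$, and a demand $r$, one can find in time
$\mu\epsilon^{-2}\log^{O(1)}n$ a flow $h$ routing $r$ and a potential $\phi$,
feasible on all the edges, with $\cost(h)\le(1+\epsilon)\,\phi\cdot r$.
\end{theorem}

We call this algorithm \texttt{solve}. We fix
\[
 k=\lceil\log^{c}n\rceil ,
\]
where the constant $c\ge10$ is large enough that \texttt{solve} takes time
$O(\mu k)$. Note that $\log k=O(\log\log n)$.

Leaves need not be passed to \texttt{solve}. To \textit{trim} a leaf, we route its
demand across its only edge, add that demand to its neighbor, and delete the
leaf. A potential on the remaining graph is extended to the leaf by giving the
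edge steepness $1$, in the direction of the flow. The extension increases
$\cost(h)$ and $\phi\cdot r$ by the same amount, and so preserves the guarantee of
Theorem~\ref{thm:solve}.

\subsection{Spanners and Samples}

A \textit{class} consists of the edges with lengths in $(L/2,L]$, where $L$ is a
power of two. Each of our graphs has $O(\log n)$ classes.

\begin{proposition}[Spanners \cite{Awe85,PS89}]\label{pro:spanner}
Given an integer $j\geq 1$ and a multigraph with $\nu$ vertices and $\mu$ edges,
one can find in time $O(\mu+\nu\log n)$ a set of $O(\nu^{1+1/j}\log n)$ edges such
that every potential feasible on this set has steepness $O(j)$ on all edges.
\end{proposition}

\begin{proof}
Treat each class separately. Grow a breadth-first ball until the next layer would
multiply its size by at most $\nu^{1/j}$. Keep the search tree, including that
layer, delete the ball, and repeat. The ends of every edge of the class are then
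joined by a path of $O(j)$ kept edges of the class.
\end{proof}

Suppose that we draw $N$ edges uniformly and independently from a set $D$. If a
fixed subset has density $y$ in $D$ and density $\hat y$ in the sample, then the
Chernoff bound gives
\begin{equation}\label{eq:chernoff}
 \Pr[\hat y<y/2]\le e^{-Ny/8}.
\end{equation}

\section{Finding Steep Edges}\label{sec:steep}

In this section we consider a multigraph with far fewer vertices than edges. We
select a small set of its edges. Given a potential that is feasible on this set,
we want to find the very steep edges in much less time than it takes to read
them all.

\begin{theorem}[Steep Edges]\label{thm:steep}
Let $C$ be a connected multigraph on a set $R$ of $O(m/k^{12})$ vertices, with at
most $m$ edges and positive integer lengths at most $n^{O(1)}$. The algorithm
\texttt{prepare}, given below, takes time $O(m\log k)$. It outputs a set $S$ of
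$O(m/k^2)$ edges, and its random choices determine a number
$\theta_e\in\{\theta,k\}$ for each edge $e$, where
\[
 \theta=O\left(\sqrt{\log n\log k}\right)
 \qquad\mbox{and}\qquad \Pr[\theta_e=k]\le1/k .
\]
With probability $1-o(1)$, the following hold for every potential $\phi$ that is
feasible on $S$.
\begin{itemize}
\item[(a)] Every edge has steepness at most $k$.
\item[(b)] At most $m/k^8$ edges have steepness greater than $4$.
\item[(c)] With high probability over its own random choices,
 $\mathtt{report}(\phi)$ takes time $O(m/k^2)$ and returns a set of edges of
 steepness greater than $4$ that includes every edge $e$ of steepness greater
 than $\theta_e$.
\end{itemize}
\end{theorem}

The numbers $\theta_e$ appear only in the analysis. An edge with $\theta_e=k$ is
one on which a randomized test has erred.

We need two facts about the lazy random walk on a multigraph $H$ with at most $n$
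vertices. At each step this walk stays where it is with probability $1/2$, and
otherwise crosses a uniformly random incident edge. At an isolated vertex it
always stays. Let $P$ be its transition matrix, and let $p_v^t$ be its
distribution after $t$ steps from $v$. Let $X_0,X_1,\dots$ be the walk started
from the stationary distribution $\pi$, which is proportional to the degrees.

The first fact is an instance of the entropy method of Kaimanovich and
Vershik~\cite{KV83} (see also~\cite{BDKY15}). It does not require $H$ to be an
expander, or even to be connected.

\begin{lemma}[Overlap]\label{lem:overlap}
The average of $\|p_u^t-p_v^t\|_1$ over the edges $uv$ of $H$ is at most
$2\sqrt{2\ln n/t}$.
\end{lemma}

\begin{proof}
Let $h_i$ be the entropy of $X_i$ conditioned on $X_0$. By stationarity and the
Markov property, $h_{i+1}-h_i$ equals the conditional mutual information
$I(X_1;X_{i+1}\mid X_0)$. By the data processing inequality, this is
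non-increasing in $i$. As $h_0=0$ and $h_{t+1}\le\ln n$, we get
\[
 \E\,\mathrm{KL}\left(p^t_{X_1}\,\big\|\,p^{t+1}_{X_0}\right)
 =I(X_1;X_{t+1}\mid X_0)\le\frac{\ln n}{t}.
\]
Pinsker's inequality and Jensen's inequality now give
$\E\|p^t_{X_1}-p^{t+1}_{X_0}\|_1\le\sqrt{2\ln n/t}$. If $(u,v)$ is a uniformly
random arc of $H$, then the left side equals
\[
 \tfrac12\E\|p_u^t-p_u^{t+1}\|_1+\tfrac12\E\|p_v^t-p_u^{t+1}\|_1
 \ \ge\ \tfrac12\E\|p_u^t-p_v^t\|_1 . \qedhere
\]
\end{proof}

The second fact follows from the martingale decomposition of Lyons and
Zheng~\cite{LZ88}, in the discrete form used in~\cite{NPSS06}.

\begin{lemma}[Displacement]\label{lem:displace}
If $|\nabla_e\phi|\le L$ on every edge of $H$, then for every $z>1$,
\[
 \Pr\left[|\phi(X_t)-\phi(X_0)|>zL\right]\le4e^{-(z-1)^2/(8t)}.
\]
\end{lemma}

\begin{proof}
Let $g=P\phi-\phi$, so that $|g|\le L$ everywhere. Set
\[
 M=\sum_{i<t}\bigl(\phi(X_{i+1})-\phi(X_i)-g(X_i)\bigr),\qquad
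 M'=\sum_{i<t}\bigl(\phi(X_i)-\phi(X_{i+1})-g(X_{i+1})\bigr).
\]
Then $M$ is a sum of $t$ martingale differences bounded by $2L$. Since the walk is
reversible, so is $M'$ when it is read backwards. Moreover,
\[
 M-M'=2\bigl(\phi(X_t)-\phi(X_0)\bigr)+g(X_t)-g(X_0).
\]
The event in the lemma therefore forces $|M|$ or $|M'|$ to exceed $(z-1)L$, and
the bound follows from Azuma's inequality.
\end{proof}

We set $t=\lceil2^{15}\ln n\rceil$, and choose $z=O(\sqrt{t\log k})$ so that the
bound of Lemma~\ref{lem:displace} is at most $1/k^2$. We let $\theta=4z$.

\begin{trivlist}
\item[] \textbf{Algorithm:} $S=\mathtt{prepare}(C)$
\begin{enumerate}
\item Let $S$ be the set given by Proposition~\ref{pro:spanner} with
 $j=\lceil\log n\rceil$.
\item For each class, let $D$ be its set of edges, and perform the following
 \textit{stage} until $D$ is empty.
 \begin{enumerate}
 \item Draw $N=|R|k^9$ edges uniformly and independently from $D$, and add them to
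  $S$. Let $H$ be the multigraph that they form on $R$, and let $P$ be its lazy
  walk.
 \item For $\Theta(\log k)$ vectors $\xi\in\mathbb{R}^R$ with independent standard
  Cauchy entries, compute $P^t\xi$.
 \item \textit{Accept} each edge $uv\in D$ for which
  $|(P^t\xi)(u)-(P^t\xi)(v)|\le1/2$ for a majority of the vectors $\xi$. Store $H$,
  along with adjacency lists for the accepted edges.
 \item If fewer than half of the edges of $D$ were accepted, fail. Otherwise,
  remove the accepted edges from $D$.
 \end{enumerate}
\end{enumerate}
\end{trivlist}

\begin{trivlist}
\item[] \textbf{Algorithm:} $\mathtt{report}(\phi)$

\noindent For each stage, with graph $H$ and class $(L/2,L]$:
\begin{enumerate}
\item From each $v\in R$, run $\Theta(\log n)$ fresh lazy walks of length $t$ in
 $H$. \textit{Mark} $v$ if more than $1/7$ of them end at vertices $x$ with
 $|\phi(x)-\phi(v)|>zL$.
\item Examine the edges accepted in this stage that have a marked end, and return
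 those of steepness greater than $4$.
\end{enumerate}
\end{trivlist}

\begin{proof}[Proof of Theorem~\ref{thm:steep}]
Since $D$ halves in each stage, there are $O(\log n)$ stages per class, and the
sizes of all the sets $D$ sum to at most $2m$. So
$|S|=O(|R|k^9\log^2n)=O(m/k^2)$. Steps 1, 2(a) and 2(b) take total time $O(m)$, and
step 2(c) takes total time $O(m\log k)$.

Fix a stage. We claim that, with high probability, the densities $y$ in $D$ and
$\hat y$ in the sample satisfy
\begin{itemize}
\item[(i)] $y\le2\hat y+k^{-8}|A|/|R|$ for the set of edges leaving $A$, for every
 $A\subseteq R$;
\item[(ii)] $y\le2\hat y+k^{-8}$ for the set of edges with an end in $A$, for every
 $A\subseteq R$; and
\item[(iii)] $y\le2\hat y+k^{-8}$ for the set $\{e:|\nabla_e\psi|\ge2\}$, for every
 integer potential $\psi$ with values between $0$ and the total length of $C$.
\end{itemize}
Each inequality is trivial unless $y$ exceeds its additive term. By
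\eqref{eq:chernoff}, a set $A$ violates (i) with probability at most
$e^{-k|A|/8}$, and there are at most $n^{|A|}$ sets of its size. Parts (ii) and
(iii) concern $n^{O(|R|)}$ sets, each of which fails with probability at most
$e^{-k|R|/8}$. This proves the claim.

We next show that most edges are accepted. Write $p_v=p_v^t$, and let
$A_{x,s}=\{v:p_v(x)>s\}$. Then
\[
 \|p_u-p_v\|_1=\sum_x\int_0^\infty\mathbf{1}[uv\mbox{ leaves }A_{x,s}]\,ds
 \qquad\mbox{and}\qquad
 \sum_x\int_0^\infty|A_{x,s}|\,ds=|R| .
\]
So, (i) and Lemma~\ref{lem:overlap} bound the average of $\|p_u-p_v\|_1$ over $D$ by
$4\sqrt{2\ln n/t}+k^{-8}\le1/16$. Thus at least $3/4$ of the edges of $D$ have
$\|p_u-p_v\|_1\le1/4$.

Step 2(c) is Indyk's test for $\ell_1$ distance~\cite{Ind06}. The difference
$(P^t\xi)(u)-(P^t\xi)(v)$ is distributed as $\|p_u-p_v\|_1$ times a standard Cauchy
variable, and the absolute value of such a variable has median $1$. With a
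suitable constant in step 2(b), an edge with $\|p_u-p_v\|_1\le1/4$ is rejected with
probability at most $1/k^2$, and an edge with $\|p_u-p_v\|_1>1$ is accepted with
probability at most $1/k^2$. By Markov's inequality, a stage fails with
probability $O(1/k^2)$, so \texttt{prepare} fails with probability $o(1)$. We set
$\theta_e=k$ if $e=uv$ is accepted in a stage in which $\|p_u-p_v\|_1>1$, and
$\theta_e=\theta$ otherwise. Then $\Pr[\theta_e=k]\le O(\log n)/k^2\le1/k$.

Now let $\phi$ be feasible on $S$. Part (a) follows from
Proposition~\ref{pro:spanner}. For (b), shift $\phi$ so that its minimum is $0$. As
$S$ connects $R$, its maximum is at most the total length of $C$. For the class
$(L/2,L]$, let $\psi=\lfloor\phi/L\rfloor$. Every sampled edge of the class has
$|\nabla_e\psi|\le1$, while every edge of the class with steepness greater than $4$
has $|\nabla_e\psi|\ge2$. Applying (iii) to the first stage of each class proves (b).

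For (c), fix a stage, let $Z_v=\{x:|\phi(x)-\phi(v)|\le zL\}$, and let
$\rho_v=1-p_v(Z_v)$. With high probability, every marked vertex has
$\rho_v\ge1/10$ and every unmarked vertex has $\rho_v\le1/5$.
Lemma~\ref{lem:displace} says that $\sum_v\pi(v)\rho_v\le1/k^2$. Hence the marked
vertices have stationary measure at most $10/k^2$, and they touch at most a
$20/k^2$ fraction of the sample. By (ii), they touch $O(|D|/k^2)$ edges of $D$.
Summing over the stages, we find that $O(m/k^2)$ edges are examined. The walks take
time $O(|R|\log^4n)$, which is smaller.

Finally, consider an edge $e=uv$ that was accepted in this stage and has no marked
end. If $\theta_e=k$, then its steepness is at most $\theta_e$ by (a). Otherwise
$\|p_u-p_v\|_1\le1$, and so
\[
 p_u(Z_u)+p_u(Z_v)\ \ge\ \tfrac45+\left(\tfrac45-\tfrac12\right)\ >\ 1 .
\]
Thus $Z_u$ and $Z_v$ intersect, and $|\nabla_e\phi|\le2zL$. The steepness of $e$ is
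then at most $4z=\theta_e$.
\end{proof}

\section{The Forest}\label{sec:forest}

To apply Theorem~\ref{thm:steep} to a sparse graph, we must first reduce the number
of vertices. We do so with a rooted forest $F$ whose nodes include $V$ and whose
roots lie in $V$. Its other nodes always have demand zero. For an edge $e=uv$ of
$G$, let $\sigma_e$ be the distance between $u$ and $v$ in the tree obtained from
$F$ by identifying all the roots.

\begin{theorem}[Forest]\label{thm:forest}
In expected time $O(m(\log\log n)^2)$, one can construct a random forest $F$ with
$O(n)$ nodes, depth $O(\log n)$ and positive integer lengths at most $n^{O(1)}$,
such that
\begin{itemize}
\item[(1)] with high probability, $F$ has $O(n/k^{12})$ roots,
\item[(2)] any flow in $F$ can be converted, within the same time bound, into a flow
 in $G$ that routes the same demand at no greater cost, and
\item[(3)] $\E\,\sigma_e=O(\ell_e\log k)$ for every edge $e$ of $G$.
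\end{itemize}
\end{theorem}

\begin{proof}
The construction is given below. Part (1) is a Chernoff bound, and the other claims
are Lemmas~\ref{lem:build} and~\ref{lem:stretch}.
\end{proof}

\subsection{Constructing the Forest}

Let $q=k^{-12}$. Place one fixed vertex in a set $R$, and add each other vertex
independently with probability $q$. These will be the roots. Order the remaining
vertices uniformly at random. Choose $\beta$ uniformly in $[0,1)$, and let
$r_i=2^{i+\beta}$ for each integer $i\ge-1$.

The \textit{center} of $v$ at level $i$, written $c_i(v)$, is the symbol $*$ if
$d(v,R)\le r_i$. Otherwise, it is the earliest vertex within distance $r_i$ of $v$.
Above some level $O(\log n)$, all centers are $*$. The \textit{address} of $v$ is the
list of the pairs $(i,c_i(v))$ for which $c_i(v)\ne c_{i+1}(v)$, in decreasing order
of $i$. A root has the empty address. As $r_{-1}<1$, the address of any other vertex
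ends with a pair whose center is that vertex.

The nodes of $F$ are the roots and the non-empty prefixes of addresses. We identify
each $v\notin R$ with its full address. For each prefix, we choose as its
\textit{representative} a vertex whose address begins with it. The parent of a prefix
is obtained by removing its last pair. If there is only one pair, the parent is a
root nearest to the representative. When the last pair has level $i$, the edge to the
parent has length $6\cdot2^i$.

Finally, we splice out each node outside $V$ that has just one child, adding the
lengths of its two edges. Every leaf belongs to $V$, so at most $2n$ nodes remain.

\begin{lemma}\label{lem:build}
The construction, and the conversion in part (2) of Theorem~\ref{thm:forest}, can be
carried out in expected time $O(m(\log\log n)^2)$.
\end{lemma}

\begin{proof}
Run Dijkstra's algorithm from $R$, and label each vertex $v$ with $d(v,R)$. Then run
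it from each other vertex $x$ in the random order, visiting only the vertices whose
labels it strictly decreases. If $v$ is visited, then so is every vertex on a shortest
path from $x$ to $v$. So the distances found are correct, and we obtain a shortest path
tree from $x$ to the visited vertices.

Suppose that $x$ is the $j$th closest vertex to $v$. The search from $x$ visits $v$
only if none of the $j$ closest vertices is a root and $x$ is the earliest of them.
The expected number of visits to $v$ is therefore at most
\begin{equation}\label{eq:harmonic}
 \sum_{j\ge1}\frac{(1-q)^j}{j}=\ln\frac1q=O(\log k).
\end{equation}
The keys are polynomially bounded integers, so a priority queue operation takes
expected time $O(\log\log n)$~\cite{vEB77}. If $c_i(v)\ne*$, then $c_i(v)$ is the first
vertex whose search visited $v$ at distance at most $r_i$. We can thus read off the
addresses from the visits, by binary search on $i$, and insert them into a trie.

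Undo the splicing, and locate each prefix at the center named in its last pair.
Consider a prefix with last pair $(i,x)$ and representative $v$. Its parent is located
at $c_{i+1}(v)$, or at the root nearest to $v$. The walk from $x$ to $v$ and on to that
location has length at most $r_i+r_{i+1}\le6\cdot2^i$. It consists of two paths in our
shortest path trees, each ending at the source of its tree. We send the flow on the
edge of $F$ along this walk. All of these paths are added up by one bottom-up pass over
each shortest path tree.
\end{proof}

\begin{lemma}\label{lem:stretch}
For every edge $e=uv$ of $G$, $\E\,\sigma_e=O(\ell_e\log k)$.
\end{lemma}

\begin{proof}
If $u$ and $v$ are both roots, then $\sigma_e=0$. Otherwise, let $i$ be the highest
level at which their centers differ. Their addresses agree above level $i$, so
$\sigma_e\le2\sum_{j\le i}6\cdot2^j\le24r_i$.

List the vertices as $x_1,x_2,\dots$ in order of distance from $\{u,v\}$. If one of the
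two centers at level $i$ is $*$, then $r_i$ lies between $d(u,R)$ and $d(v,R)$. If
neither is, let $x_j$ be the earliest vertex within distance $r_i$ of $\{u,v\}$. Then
$r_i$ lies between $d(u,x_j)$ and $d(v,x_j)$. Also, none of $x_1,\dots,x_j$ is a root and
$x_j$ is the earliest of them. This last event is independent of $\beta$, and has
probability at most $(1-q)^j/j$.

Each of the intervals just named has length at most $\ell_e$. For a fixed interval $J$,
the expectation over $\beta$ of $\sum_ir_i\mathbf{1}[r_i\in J]$ is at most $|J|/\ln2$. By
\eqref{eq:harmonic},
\[
 \E\,\sigma_e\le\frac{24\,\ell_e}{\ln2}\left(1+\ln\frac1q\right). \qedhere
\]
\end{proof}

\subsection{Routing with the Forest}

Set $\lambda_e=\sigma_e+\ell_e$ for every edge $e$ of $G$. We define a connected
multigraph $C$ on the roots, which we call the \textit{core}. For each edge $e$ of $G$
whose ends lie in different trees of $F$, it has an edge of length $\lambda_e$ between
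the roots of those trees. This edge stands for the path that descends one tree,
crosses $e$, and climbs the other.

We run $S=\mathtt{prepare}(C)$ once. An edge $e$ of $G$ inherits the number $\theta_e$
from its core edge, and we set $\theta_e=\theta$ if it has none. The next algorithm takes
a demand $r$ and a set $X\subseteq E$ of edges on which the potential must be feasible.

\begin{trivlist}
\item[] \textbf{Algorithm:} $(h,\phi)=\mathtt{route}(r,X)$
\begin{enumerate}
\item Form the graph $F\cup X\cup S$. While it has a leaf that is neither a root nor an
 end of an edge of $X$, trim that leaf. Call the result $K$.
\item Repeat $k$ times: apply \texttt{solve} to $K$ and the trimmed demand, apply
 \texttt{report} to the restriction of the resulting potential to $R$, and add the
 reported core edges to $K$.
\item Average the $k$ flows, average the $k$ potentials, and extend both averages to the
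 trimmed nodes.
\end{enumerate}
\end{trivlist}

\begin{lemma}[Routing]\label{lem:route}
Assume that the conclusions of Theorems~\ref{thm:steep} and~\ref{thm:forest} hold, and
that $|X|=O(m/k^3)$. With high probability, \texttt{route} takes time $O(m)$, the flow
$h$ routes $r$ in $F\cup X\cup C$, and
\begin{itemize}
\item[(1)] $\cost(h)\le(1+\epsilon)\,\phi\cdot r$,
\item[(2)] $|\nabla_e\phi|\le\ell_e$ for every $e\in X$,
\item[(3)] $|\nabla_e\phi|\le5\lambda_e$ for all but $m/k^8$ edges $e\in E$, and
\item[(4)] $|\nabla_e\phi|\le(\theta_e+2)\lambda_e$ for every $e\in E$.
\end{itemize}
\end{lemma}

\begin{proof}
The nodes that survive trimming are the roots, the ends of the edges of $X$, and their
ancestors. Each call to \texttt{report} adds at most $m/k^8$ edges. So $K$ always has
$O(m/k^2)$ edges, and each of the $k$ repetitions takes time $O(m/k)$.

Parts (1) and (2) hold in each repetition, and they are preserved by averaging and by
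extension. For the same reason, $\phi$ is feasible on $F\cup S$. If $e$ has both ends in
one tree, then $|\nabla_e\phi|\le\sigma_e\le\lambda_e$. If not, and its core edge has
steepness $s$, then
\[
 |\nabla_e\phi|\le\sigma_e+s\lambda_e\le(s+1)\lambda_e .
\]
Part (3) now follows from Theorem~\ref{thm:steep}(b).

A core edge whose steepness exceeds $\theta_e$ in some repetition is reported, and all
later potentials are feasible on it. In that one repetition, its steepness is at most
$k$. Its steepness under the average of the $k$ potentials is therefore at most
$\theta_e+1$, which proves (4).
\end{proof}

\section{Dense Graphs}\label{sec:dense}

Our first algorithm needs neither the forest nor the random walks. It is Clarkson's
method, started from a spanner. It shows in the simplest setting how a bound on a single
violation controls the number of passes.

\begin{theorem}[Dense]\label{thm:dense}
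Fix $\gamma>0$, and let $m\ge n^{1+\gamma}$. With high probability, one can route $b$ at
cost at most $(1+\epsilon)\opt$ in time $O(m/\epsilon)$.
\end{theorem}

\begin{proof}
Let $K$ consist of the edges given by Proposition~\ref{pro:spanner} with
$j=\lceil2/\gamma\rceil$, together with $\lceil\sqrt{mn}\rceil$ uniformly random edges.
Repeat the following $T=\lceil1/\epsilon\rceil$ times: apply \texttt{solve} to $K$ and
$b$, and add to $K$ every edge of $G$ with steepness greater than $1$. Return the
cheapest of the flows found.

The set of edges with steepness greater than $1$ is determined by the position of the
potential in an arrangement of $2m$ hyperplanes in $\mathbb{R}^n$. So there are
$m^{O(n)}$ such sets. By \eqref{eq:chernoff}, with high probability each one that misses
the sample has $O(\sqrt{mn}\log n)$ edges. As $\sqrt{mn}\le mn^{-\gamma/2}$, the calls to
\texttt{solve} take total time $o(m)$.

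Each edge has steepness greater than $1$ in at most one round, and in that round its
steepness is $O(j)=O(1)$. The average of the $T$ potentials therefore has steepness at
most $1+O(\epsilon)$ everywhere. By \eqref{eq:dual}, its inner product with $b$ is at
most $(1+O(\epsilon))\opt$. One of the potentials does as well as the average, and the
flow found with it costs at most $(1+O(\epsilon))\opt$.
\end{proof}

\section{General Graphs}\label{sec:general}

When $G$ is sparse, a potential produced by \texttt{route} may be mildly infeasible on
most edges, and we cannot add them all to $X$. We instead send flow along these edges,
in amounts that we adjust by multiplicative weights~\cite{AHK12}. An edge is added to
$X$ if its weight grows by a factor of $k^8$, or if it is one of the exceptions in
Lemma~\ref{lem:route}(3). Because the growth of the weights is capped, the usual factor
of $\log n$ in the analysis of this method becomes $\log k$.

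\begin{theorem}[General]\label{thm:main}
Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges and positive
integer lengths at most $n^{O(1)}$, and let $1/\log n\le\epsilon\le1$. Given a demand
$b$, one can find in time
\[
O\left(m\,\epsilon^{-1}\sqrt{\log n}\,(\log\log n)^{3/2}
 + m\,\epsilon^{-2}(\log\log n)^{3}\right)
\]
a flow that routes $b$ and that, with probability at least $2/3$, has cost at most
$(1+\epsilon)\opt$.
\end{theorem}

The cheapest of $j$ independent runs fails with probability at most $3^{-j}$.

The algorithm uses the parameters
\[
 T=\left\lceil\frac{\theta\ln k}{\epsilon}+\frac{\ln^3k}{\epsilon^2}\right\rceil
 \qquad\mbox{and}\qquad \eta=\sqrt{\frac{\ln k}{T}} .
\]
We have $T\le k$ and $1/k\le\eta\le1/2$. An arc is \textit{active} if its edge is not in
$X$.

\begin{trivlist}
\item[] \textbf{Algorithm:} $\mathtt{transship}(G,b)$
\begin{enumerate}
\item Construct $F$, $C$ and $S$. Set $X=\emptyset$, and let $U$ be the cost of the flow
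 returned by $\mathtt{route}(b,\emptyset)$. Give every arc $a$ the weight
 $w_a=w_0=U/(k^3m)$.
\item For $i=1$ to $T$:
 \begin{enumerate}
 \item Let $f_i$ send $w_a/(6\lambda_a)$ along each active arc $a$, and nothing along
  the other arcs.
 \item Set $(h_i,\phi_i)=\mathtt{route}(b-Bf_i,X)$.
 \item Say that an edge $e\notin X$ \textit{jumps} if $|\nabla_e\phi_i|>5\lambda_e$. Add
  every edge that jumps to $X$.
 \item For each arc $a$ that is still active, multiply $w_a$ by $1+\eta g_{a,i}$, where
  \[
   g_{a,i}=\frac{\nabla_a\phi_i-\ell_a}{6\lambda_a}.
  \]
 \item Add to $X$ every edge that has an arc of weight at least $k^8w_0$.
 \end{enumerate}
\item Choose $i$ to minimize $\cost(f_i)+\cost(h_i)$. Convert $h_i$ into a flow in $G$,
 and return its sum with $f_i$.
\end{enumerate}
\end{trivlist}

In step 2(d) we have $|g_{a,i}|\le1$, so the weights stay positive and below $2k^8w_0$.

Fix an optimal flow $f^*$, independently of the algorithm. By
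Theorem~\ref{thm:forest}, $\E\lambda_e=O(\ell_e\log k)$. Conditioned on $F$, we have
$\E\theta_e\le\theta+1$. So, by Markov's inequality, with probability at least $9/10$ we
have both
\begin{equation}\label{eq:good}
 \sum_af_a^*\lambda_a=O(\log k)\,\opt
 \qquad\mbox{and}\qquad
 \sum_af_a^*(\theta_a+2)\lambda_a=O(\theta\log k)\,\opt .
\end{equation}
In the next two lemmas we assume \eqref{eq:good}, and that none of the events of
probability $o(1)$ in Sections~\ref{sec:steep} and~\ref{sec:forest} occurs.

By \eqref{eq:dual}, \eqref{eq:good} and Lemma~\ref{lem:route}(4), every potential $\phi$
returned by \texttt{route} has $\phi\cdot b\le k\,\opt/2$. It follows that
\[
 \opt\le U\le k\,\opt .
\]
Let $\Gamma_i=\sum_aw_ag_{a,i}$, where the sum is over the arcs that are active at the
start of round $i$, with their weights at that time. By \eqref{eq:dual},
$\Gamma_i=\phi_i\cdot Bf_i-\cost(f_i)$. So Lemma~\ref{lem:route}(1) gives
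\begin{equation}\label{eq:round}
 0\ \le\ \frac{\cost(f_i)+\cost(h_i)}{1+\epsilon}
 \ \le\ \cost(f_i)+\phi_i\cdot(b-Bf_i)\ =\ \phi_i\cdot b-\Gamma_i .
\end{equation}
The first lemma bounds the terms $\Gamma_i$, and shows that $X$ stays small enough for
Lemma~\ref{lem:route} to apply. The second bounds the terms $\phi_i\cdot b$.

\begin{lemma}\label{lem:weights}
At all times $|X|=O(m/k^3)$. Moreover, $\sum_{i\le T}\Gamma_i\ge-4T\,\opt/k$.
\end{lemma}

\begin{proof}
We use induction on the number $j$ of completed rounds, so we may apply
Lemma~\ref{lem:route} in rounds $1,\dots,j$. Consider the terms $w_ag_{a,i}$ that make up
$\Gamma_1+\dots+\Gamma_j$. If the edge of $a$ does not jump in round $i$, the term equals
the change in $w_a$ divided by $\eta$. If it does jump, then $w_a<k^8w_0$, and
$|g_{a,i}|\le k$ by Lemma~\ref{lem:route}(4). At most $m/k^8$ edges jump in each round,
so the terms of the second kind have total absolute value at most
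\[
 T\cdot\frac{2m}{k^8}\cdot k^9w_0=\frac{2TU}{k^2}\le\frac{2T\,\opt}{k}.
\]
Thus the weights after round $j$ satisfy
\begin{equation}\label{eq:telescope}
 \sum_{i\le j}\Gamma_i\ \ge\ \frac1\eta\sum_a(w_a-w_0)-\frac{2T\,\opt}{k}.
\end{equation}
By \eqref{eq:round}, the left side is at most
$\sum_{i\le j}\phi_i\cdot b\le Tk\,\opt\le k^2U$. Hence $\sum_aw_a\le2k^2U$. An edge added
in step 2(e) keeps an arc of weight at least $k^8w_0=k^5U/m$, so there are at most
$2m/k^3$ such edges. At most $Tm/k^8$ edges are added in step 2(c). This proves the first
claim.

For the second, take $j=T$ in \eqref{eq:telescope}. The weights are positive, and
$2mw_0/\eta\le2U/k^2\le2\,\opt/k$.
\end{proof}

\begin{lemma}\label{lem:average}
$\displaystyle\frac1T\sum_{i\le T}\phi_i\cdot b\le(1+O(\epsilon))\,\opt$.
\end{lemma}

\begin{proof}
Fix an arc $a$. We bound $\sum_i(\nabla_a\phi_i-\ell_a)$ by dividing the rounds into three
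kinds.

Let $I$ be the set of rounds in which $w_a$ is updated. Since $\ln(1+x)\ge x-x^2$ for
$|x|\le1/2$, and since the final weight is less than $2k^8w_0$,
\[
 \sum_{i\in I}g_{a,i}\le\frac{\ln(2k^8)}{\eta}+\eta T=O\left(\sqrt{T\log k}\right).
\]
So these rounds contribute at most $O(\lambda_a\sqrt{T\log k})$. There is at most one round
in which the edge of $a$ jumps, and it contributes at most $(\theta_a+2)\lambda_a$ by
Lemma~\ref{lem:route}(4). In every other round the edge is already in $X$, and the
contribution is at most zero by Lemma~\ref{lem:route}(2).

We multiply by $f_a^*/T$ and sum over the arcs. By \eqref{eq:dual} and \eqref{eq:good},
\[
 \frac1T\sum_{i\le T}\phi_i\cdot b-\opt
 \ \le\ O\left(\sqrt{\frac{\log^3k}{T}}+\frac{\theta\log k}{T}\right)\opt
 \ =\ O(\epsilon)\,\opt . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Our assumptions hold with probability at least $9/10-o(1)$. When they do, we average
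\eqref{eq:round} over the rounds and apply Lemmas~\ref{lem:weights} and~\ref{lem:average}.
As $1/k\le\epsilon$, some round has
\[
 \cost(f_i)+\cost(h_i)\le(1+O(\epsilon))\,\opt .
\]
To convert $h_i$, we replace each core edge by the path that it stands for, adding up the
flows on tree paths in one pass over $F$. We then apply Theorem~\ref{thm:forest}(2). The
cost does not increase, and the sum of the resulting flow and $f_i$ routes $b$.

Steps 1 and 3 take expected time $O(m(\log\log n)^2)$. By Lemmas~\ref{lem:route}
and~\ref{lem:weights}, each round takes time $O(m)$. We stop the algorithm if
\texttt{prepare} fails or if the time exceeds a large constant multiple of $mT$, and in
that case we route $b$ along any spanning tree of $G$. With a suitable constant, the
probability of success remains above $2/3$. The stated running time is $O(mT)$, because
$\log k=O(\log\log n)$ and $\theta=O(\sqrt{\log n\log\log n})$.
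\end{proof}

\end{document}
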